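\documentclass{amsart}
\usepackage{hyperref,paralist,geometry,amssymb,amsmath,amsthm}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}^1}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Generic destruction of invariant circles without the twist condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $C^r$ generic area-preserving diffeomorphism of a closed surface or of the cylinder, $1\le r\le\infty$. No twist condition is assumed. We prove that the bounded orbits of $f$ which are periodic or non-recurrent fill a zero-dimensional set. Hence $f$ is conjugate to an irrational rotation on every invariant Jordan curve. We also prove that, for each Liouville number $\omega$, a generic $f$ has no bi-H\"older invariant circle with rotation number $\omega$. This extends Mather's destruction theorem from twist maps to all area-preserving maps. Both results come from a quantitative recurrence theorem: for finite $r$, after a random $C^r$-small perturbation, every continuum of small diameter $\rho$ returns within distance $O(\rho)$ of itself at some time
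$$0<|n|\le\rho^{-(3r+12)}.$$
After the same perturbation, all bi-H\"older invariant circles are Diophantine.
\end{abstract}
\maketitle

\section{Introduction}
A monotone twist map has a homotopically non-trivial invariant circle with irrational rotation number $\omega$ exactly when the Peierls barrier $P_\omega$ vanishes identically. Mather \cite{Ma87,Ma88} used this criterion to show that a circle with Liouville rotation number can be destroyed by a $C^\infty$-small perturbation. Chen and Cheng \cite{CC} proved that the barrier is H\"older continuous in the map, and deduced that the absence of such a circle is an open and dense property. Together with Moser's theorem, this says that the rotation numbers which occur robustly among smooth twist maps are exactly the Diophantine ones.

These arguments depend on the twist condition. It provides the variational principle, it makes the circle a Lipschitz graph, and it allows only one such circle for each irrational $\omega$. A general area-preserving map can have infinitely many circles with the same rotation number, and a perturbation which destroys one of them can create others. The circles may meander instead of being graphs \cite{Si,KKP}. To our knowledge, the generic results available in this setting for large $r$ exclude only rational rotation numbers; see Mather \cite{Ma81}, Franks and Le Calvez \cite{FL}, Girard \cite{Gi}, and Koropecki, Le Calvez and Nassiri \cite{KLN}. Nor does Denjoy's theorem describe the dynamics on an invariant circle, since the circle need not be smooth. Wandering intervals occur even for twist maps, in class $C^{3-\varepsilon}$ by Herman \cite{He} and in class $C^\infty$ by Wang \cite{Wa}.

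In this paper we drop the twist condition. For a $C^r$ generic area-preserving diffeomorphism, $1\le r\le\infty$, we prove the following.
\begin{enumerate}[(1)]
\item The bounded orbits which are periodic or non-recurrent fill a zero-dimensional set. In particular the conclusion of Denjoy's theorem holds on every periodic Jordan curve, however irregular (Theorem \ref{generic Denjoy}).
\item No periodic bi-H\"older circle has a prescribed Liouville rotation number (Theorem \ref{generic Mather}).
\end{enumerate}
The bi-H\"older condition in (2) is automatic in the setting of \cite{Ma88,CC}, and it holds for all $C^1$ circles and all quasicircles. We do not know whether it can be omitted.

In place of the Peierls barrier we use the areas lying under an arc. We show that these areas depend on only two parameters when the arc ranges over all arcs with a long return time. Parametrizing barriers by area and then counting dimensions is an idea of Cheng and Yan \cite{CY}, who applied it to ordered invariant curves of a twist map. Here there is no order, and the parameters come from the argument of Kac's lemma and plane topology. The use of independent random perturbations with the Borel--Cantelli lemma is in the spirit of Kaloshin and Hunt \cite{KH}.

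Section 2 contains two lemmas on families of plane arcs, and Section 3 constructs the perturbation. The main results, Theorem \ref{main 1} and Theorem \ref{main 2}, are proved in Section 4. They describe almost every perturbation of an arbitrary area-preserving homeomorphism. In Section 5 we deduce the generic statements.

\subsection{Area-preserving maps}
Let $\s=\R/\Z$, and let $\|t\|$ be the distance from $t$ to $\Z$. Throughout, $S$ is either a closed connected surface with a smooth area form and a Riemannian distance $d$, or the standard cylinder $\s\times\R$. In the first case $K=S$. In the second case $K$ is an annulus $\s\times[-N,N]$ with $N$ a positive integer. We write $\D^r$ for the space of area-preserving $C^r$ diffeomorphisms of $S$, with the topology of $C^r$ convergence on compact sets. It is a Baire space.

A \emph{continuum} is a compact connected set with more than one point. Each of its points lies in subcontinua of arbitrarily small diameter. A set is \emph{zero-dimensional} if its topology has a basis of sets which are both open and closed. Such a set is totally disconnected. A countable union of totally disconnected compact subsets of $S$ is zero-dimensional (\cite{HW}, Chapter II).

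\begin{defn}
A point $z$ is \emph{recurrent} for a homeomorphism $f$ if $\liminf_{|n|\to\infty}d(f^nz,z)=0$. It is \emph{exceptional} if its orbit is relatively compact and it is either periodic or not recurrent.
\end{defn}

A point which is recurrent for $f$ is recurrent for every power of $f$ \cite{Go}. The set of exceptional points with orbit in $K$ is the union, over $k\ge1$, of the compact sets
\begin{equation}\label{exceptional}
\begin{split}
W_k(f)&=\{z:\ f^nz\in K\text{ for all }n,\ d(f^nz,z)\ge1/k\text{ for all }n\neq0\},\\
\Pi_k(f)&=\{z:\ f^nz\in K\text{ for all }n,\ f^kz=z\}.
\end{split}
\end{equation}

\subsection{Invariant circles}
\begin{defn}
A \emph{periodic circle} of $f$ is a Jordan curve $\Gamma\subset S$ with $f^k\Gamma=\Gamma$ for some $k\ge1$. For the least such $k$, we call $f^k|_\Gamma$ the \emph{return map}. The circle is \emph{bi-H\"older} if it has a parametrization $u:\s\to\Gamma$ such that, for some integer $L\ge1$,
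\begin{equation}\label{biholder}
L^{-1}\|t-t'\|^{L}\le d(u(t),u(t'))\le L\|t-t'\|^{1/L},\qquad t,t'\in\s.
\end{equation}
\end{defn}

Circles may be contractible. Embedded $C^1$ circles, graphs of H\"older functions and quasicircles are bi-H\"older; for quasicircles see \cite{TV}. The rotation number of $\Gamma$ is that of its return map, when this map preserves orientation. It is defined modulo $1$ and up to sign.

We use Poincar\'e's classification in the following form. A circle homeomorphism is conjugate to an irrational rotation, or has an interval of periodic points, or has an interval of non-recurrent points.

A real number $\omega$ is \emph{Diophantine} if $\|j\omega\|\ge cj^{-\tau}$ for some $c>0$, $\tau\ge1$ and all $j\ge1$. Otherwise we call it \emph{Liouville}. The denominators $q_n$ of the convergents of an irrational $\omega$ satisfy
\begin{equation}\label{convergents}
\frac1{2q_{n+1}}<\|q_n\omega\|<\frac1{q_{n+1}},\qquad \|j\omega\|\ge\|q_n\omega\|\quad(0<j<q_{n+1})
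\end{equation}
for $n\ge1$. So $\omega$ is Diophantine if and only if $q_{n+1}$ is bounded by a polynomial in $q_n$.

\section{Crosscuts and barriers}
In Euclidean spaces we use the maximum norm. Let $Q=[-60,60]^2$ and $x_j=j-\frac12$ for $1\le j\le7$. We attach two vectors in $\R^7$ to an arc which runs across $0\le x\le7$. The first records areas and the second records heights.

\subsection{Thin families}
For a compact set $N\subset\R^2$, let $\widehat N$ be the union of $N$ and the bounded components of its complement. The set $\widehat N$ is compact, increases with $N$, and lies in the convex hull of $N$. Its complement is connected, and $\partial\widehat N\subset N$.

\begin{defn}
A family of compact plane sets is \emph{$\sigma$-thin} if $\area(\widehat N)\le\sigma$ for every finite union $N$ of its members.
\end{defn}

Let $R=[0,7]\times[-61,61]$. A \emph{crosscut} is an arc $\gamma\subset R\cap Q$ which joins the two vertical sides of $R$ and meets them only at its endpoints. Let $D(\gamma)$ be the component of $R\setminus\gamma$ containing the bottom side. It meets $\partial R$ in the bottom side and the parts of the vertical sides below the endpoints of $\gamma$. Define
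$$a_j(\gamma)=\area\big(D(\gamma)\cap\{j-1<x<j\}\big),\qquad1\le j\le7.$$
If $\gamma^\pm$ are the graphs of the derivatives of two functions $u^\pm$, then $a_j(\gamma^-)-a_j(\gamma^+)$ is the increment of $u^--u^+$ over $[j-1,j]$. This is the sense in which the $a_j$ replace a barrier function.

\begin{Lem}\label{area lemma}
For every finite $\sigma$-thin family of crosscuts there are functions $\lambda_0,\lambda_1$ on the family, with values in $[0,\area R]$, such that
$$|a_j(\gamma)-a_j(\gamma')|\le\sigma+|\lambda_0(\gamma)-\lambda_0(\gamma')|+|\lambda_1(\gamma)-\lambda_1(\gamma')|$$
for all members $\gamma,\gamma'$ and all $j$.
\end{Lem}
\begin{proof}
Let $N$ be the union of the family. The set $R\setminus\widehat N$ has countably many components. Each component $V$ meets $\partial R$, because its points can be joined to infinity outside $\widehat N$. Choose $e(V)\in V\cap\partial R$, and let $\nu$ be the measure $\sum_V\area(V)\,\delta_{e(V)}$ on $\partial R$.

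Let $\gamma$ be a member of the family. Each $V$ is connected and misses $\gamma$. So $V\subset D(\gamma)$ if $e(V)\in D(\gamma)$, and $V\cap D(\gamma)=\emptyset$ otherwise. Hence
$$\area\big(D(\gamma)\,\triangle\,D(\gamma')\big)\le\sigma+\nu\big(D(\gamma)\,\triangle\,D(\gamma')\big).$$
Let $\lambda_0(\gamma)$ and $\lambda_1(\gamma)$ be the $\nu$-measures of the parts of the left and right sides of $R$ which lie in $D(\gamma)$. On each side these parts are nested as $\gamma$ varies. Therefore the last term equals $|\lambda_0(\gamma)-\lambda_0(\gamma')|+|\lambda_1(\gamma)-\lambda_1(\gamma')|$.
\end{proof}

\subsection{Disjoint arcs}
Now let $\gamma\subset Q$ be any arc which meets both lines $x=0$ and $x=7$. Define
$$p_j(\gamma)=\max_{(x,y)\in\gamma}\big(y-1000|x-x_j|\big),\qquad m_i(\gamma)=\sum_{j=1}^7j^ip_j(\gamma)\quad(i=0,1,2).$$
The function $p_j$ is Lipschitz for the Hausdorff distance. Since $\gamma$ meets the line $x=x_j$, we have $|p_j(\gamma)|\le60$, and the maximum is attained only where $|x-x_j|<\frac14$.

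The next lemma rests on the familiar Davenport--Schinzel property of upper envelopes.

\begin{Lem}\label{height lemma}
There is an absolute constant $C$ such that any two disjoint arcs $\gamma,\gamma'$ as above satisfy
$$\max_j|p_j(\gamma)-p_j(\gamma')|\le C\max_i|m_i(\gamma)-m_i(\gamma')|.$$
\end{Lem}
\begin{proof}
Put $v_j=p_j(\gamma)-p_j(\gamma')$. If $v_j>0$, take a point of $\gamma$ where $p_j(\gamma)$ is attained. The vertical segment from this point up to the line $y=61$ misses $\gamma'$. If $v_j<0$, the same holds with the arcs exchanged. Segments with different $j$ are disjoint.

Suppose that $v_{j_1},\dots,v_{j_4}$ are nonzero and alternate in sign, with $j_1<\dots<j_4$. Attach to each arc its two segments. We obtain two disjoint path-connected subsets of the half-plane $y\le61$, which join interlaced pairs of boundary points. This contradicts the Jordan curve theorem.

So the nonzero $v_j$ change sign at most twice. Hence there is a polynomial $P$ of degree at most two, with leading coefficient $\pm1$ and roots among the $x_j$, such that $P(j)v_j\ge\frac14|v_j|$ for all $j$. Its coefficients are bounded. Summing over $j$ gives the lemma.
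\end{proof}

\section{The perturbation}
Fix a smooth function $w:\R\to[0,1]$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. For $s=(s_0,\dots,s_7)\in[-\frac14,\frac14]^8$ consider the shear
$$Y_s(x,y)=\Big(x,\ y+\sum_{j=1}^7s_jw(x-x_j)\Big).$$
Let $\gamma\subset[-55,55]^2$ be an arc. Whenever $a_j(\gamma)$ or $p_j(\gamma)$ is defined, we have respectively
\begin{equation}\label{shear}
a_j(Y_s\gamma)=a_j(\gamma)+s_j\int w,\qquad p_j(Y_s\gamma)=p_j(\gamma)+s_j.
\end{equation}
The first identity follows from Fubini's theorem. The second holds because both maxima are attained where $w(x-x_j)=1$.

The translation by $(s_0,0)$ and the shear $Y_s$ are time-one maps of Hamiltonians which are linear in $s$. Multiply these Hamiltonians by a fixed cutoff function, equal to $1$ on $[-70,70]^2$ and supported in $(-100,100)^2$. Composing the two new time-one maps gives a diffeomorphism $\varphi_s$, supported in $(-100,100)^2$, with
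$$\varphi_s(z)=Y_s\big(z+(s_0,0)\big),\qquad z\in Q.$$

We place copies of this model at all small scales. Fix $K$ and a finite integer $r\ge1$. Cover $K$ by the images of finitely many area-preserving charts $\kappa_i:V_i\to S$. We take each $V_i$ to be an open square, and each $\kappa_i$ to extend to a chart near $\overline{V_i}$. With every chart we include its rotation by $\pi/2$. From now on, $C$ denotes constants which depend only on $S$, $K$, $r$ and these charts, unless we say otherwise.

Fix a large integer $n_0$. A \emph{box of size} $h=2^{-n}$, $n\ge n_0$, is a map
$$b:[-100,100]^2\to S,\qquad b(z)=\kappa_i(h(z+v)),$$
where $v\in\Z^2$ and $h(v+[-100,100]^2)\subset V_i$. There are at most $Ch^{-2}$ boxes of size $h$. We write $B$ for the image of $b$, and use $b$ as a coordinate system on $B$. It multiplies areas by $h^2$. A continuum is \emph{transversal} in $b$ if, in these coordinates, it lies in $(-50,50)^2$ and meets both $\{x<-1\}$ and $\{x>8\}$.

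List the boxes as $b_1,b_2,\dots$, with sizes $h_1\ge h_2\ge\cdots$. Choose independent parameters
$$s^{(k)}\ \text{uniformly distributed in}\ [-h_k^{r+3},h_k^{r+3}]^8.$$
Let $\phi_k=b_k\circ\varphi_{s^{(k)}}\circ b_k^{-1}$, extended by the identity, and put
\begin{equation}\label{product}
\Phi_k=\phi_1\circ\dots\circ\phi_k,\qquad\Psi_k=\phi_{k+1}\circ\phi_{k+2}\circ\cdots,\qquad\Phi=\Phi_k\circ\Psi_k.
\end{equation}

These infinite compositions converge. Indeed, the two vector fields which generate $\phi_k$ have $C^{r+1}$ norm at most $Ch_k^3$, and $\sum_kh_k^3\le C2^{-n_0}$. By the usual estimates for flows, a finite composition of the $\phi_k$ and its inverse are within $C\sum h_k^3$ of the identity in $C^{r+1}$, the sum being over the factors. So the compositions and their inverses converge in $C^r$, uniformly in the parameters. We record the consequences.
\begin{enumerate}[(P1)]
\item $\Phi$, $\Phi_k$ and $\Psi_k$ are area-preserving diffeomorphisms. They are supported in a fixed compact set and depend continuously on the parameters. They and their inverses are within $C2^{-n_0}$ of the identity in $C^r$.
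\item Each $\Phi_k$ is a $C^\infty$ Hamiltonian diffeomorphism, and $\Phi_k\to\Phi$.
\item $\Psi_k$ moves each point by at most $C\sum_{l>k}h_l^{r+4}\le Ch_k^3$.
\end{enumerate}

\begin{Lem}\label{box lemma}
There are constants $C_1$ and $\Lambda$, depending only on the charts, with the following property. For every continuum $X\subset K$ of sufficiently small diameter $\rho$, there is a box $b_k$ with $\rho/C_1\le h_k\le C_1\rho$ such that $\Psi_k(X)$ is transversal in $b_k$, and $\Psi_k^{-1}(B_k)$ lies in
$$U(X):=\{z\in S:\ d(z,X)\le\Lambda\rho\}.$$
\end{Lem}
\begin{proof}
For small $\rho$, the continuum lies in one chart, at a distance from its boundary which is bounded below. Rotating the chart if necessary, we may assume that the width $\ell$ of $X$ is at least its height. Then $\ell$ is comparable to $\rho$. Choose $h=2^{-n}$ with $20h\le\ell<40h$. Choose a box of size $h$ in whose coordinates $\min_Xx\in[-3,-2]$ and $\min_Xy\in[0,1]$. Then $X\subset[-41,41]^2$ and $\max_Xx\ge17$. By (P3), $\Psi_k$ moves the points of $X$ by $O(h^2)$ in these coordinates. So $\Psi_k(X)$ is transversal. Finally, $\Psi_k^{-1}(B_k)$ contains $X$ and has diameter $O(h)$.
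\end{proof}

\section{Main results}
\subsection{Recurrence of continua}
For a homeomorphism $g$ and a continuum $X$, define the return times
$$T^\pm(X)=\inf\{n\ge1:\ g^{\pm n}(X)\cap U(X)\neq\emptyset\}.$$
They may be infinite.

\begin{The}\label{main 1}
Let $f$ be any area-preserving homeomorphism of $S$. Let $\Phi$ be the random $C^r$ diffeomorphism \eqref{product}, and put $g=f\circ\Phi$ and $A=3r+12$. Almost surely there is $\rho_0>0$ such that the following holds for every continuum $X$ of diameter $\rho\le\rho_0$ whose $g$-orbit lies in $K$.
\begin{enumerate}[(1)]
\item $\min\{T^+(X),T^-(X)\}\le\rho^{-A}$.
\item If $1\le q\le\min\{T^+(X),\rho^{-A}\}$, then $\max_{z\in X}d(g^qz,z)\ge\rho^{40A}$.
\item If $1\le n_\pm<T^\pm(X)$ and $n_\pm\le\rho^{-A}$, then
$$\max\{\diam g^{n_+}(X),\ \diam g^{-n_-}(X)\}\ge\rho^{40A}.$$
\end{enumerate}
\end{The}

\begin{Rem}
\begin{enumerate}[(1)]
\item No regularity of $f$ or of $X$ is required. In particular, no derivative of an iterate of $g$ enters the estimates.
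\item Both directions of time are needed. A short arc on a stable branch of a saddle has $T^+=\infty$, and its forward iterates shrink exponentially.
\end{enumerate}
\end{Rem}

To prove Theorem \ref{main 1}, we first vary the parameter in a single box. Let $K^+=S$ if $S$ is closed. For the cylinder, let $K^+$ be an annulus whose interior contains all the sets $\Psi_k(K)$. Fix a box $b$ of small size $h$ and an area-preserving homeomorphism $G$ of $S$. Regard $\varphi_s$ as a map of $S$ supported in $B$, and put $g_s=G\circ\varphi_s$.

We define three sets of parameters $s\in[-\frac14,\frac14]^8$. In each case we require a transversal continuum $X$ with the stated property.
\begin{itemize}
\item $E_1(T)$: $g_s^n(X)\subset\Int K^+\setminus B$ for $0<|n|\le T$.
\item $E_2(q,\eta)$: $g_s^n(X)\cap B=\emptyset$ for $0<n<q$, $g_s^q(X)\subset\Int B$, and $|g_s^qz-z|<\eta$ for all $z\in X$, in the coordinates of the box.
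\item $E_3(n_+,n_-,\delta)$: $g_s^n(X)\subset\Int K^+\setminus B$ for $-n_-\le n\le n_+$, $n\ne0$, and both $g_s^{n_+}(X)$ and $g_s^{-n_-}(X)$ have diameter less than $\delta$ in $S$.
\end{itemize}
These conditions are open in $(G,s)$. They also persist if $X$ is replaced by a transversal continuum in a small neighbourhood of $X$. So we may always take $X$ to be a polygonal arc.

The map $\varphi_s$ is the identity outside $B$. Hence, for $n\ge1$,
\begin{equation}\label{independent}
\begin{aligned}
g_s^n&=G^n\circ\varphi_s\ \text{ on }X,&&\text{if }g_s^i(X)\cap B=\emptyset\text{ for }0<i<n,\\
g_s^{-n}&=G^{-n}\ \text{ on }X,&&\text{if }g_s^{-i}(X)\cap B=\emptyset\text{ for }0<i\le n.
\end{aligned}
\end{equation}
We now bound the Lebesgue measures $|E_i|$, with constants independent of $G$.

\begin{Lem}\label{matching}
Let $\mathcal N^-$ and $\mathcal N^+$ be $\sigma$-thin families. Let $E$ be the set of $s$ for which some transversal arc $X\in\mathcal N^-$ satisfies $\varphi_s(X)\in\mathcal N^+$. Then every slice $E\cap\{s_0=\mathrm{const}\}$ has $7$-dimensional outer measure at most $C\sigma^3$.
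\end{Lem}
\begin{proof}
We may assume $\sigma\le1$. Take a finite subset of the slice whose points are more than $12\sigma$ apart. For each $s$ in it, choose an arc $X_s$ as in the statement and a crosscut $\gamma_s\subset X_s+(s_0,0)$. Since $s_0$ is fixed, the family $\{\gamma_s\}$ is $\sigma$-thin. Since $Y_s\gamma_s\subset\varphi_s(X_s)$, so is the family $\{Y_s\gamma_s\}$.

Apply Lemma \ref{area lemma} to both families. This assigns four numbers in $[0,\area R]$ to each $s$. Suppose that all four agree within $\sigma$ for $s$ and $s'$. Then \eqref{shear} gives
$$|s_j-s_j'|\int w\le|a_j(\gamma_s)-a_j(\gamma_{s'})|+|a_j(Y_s\gamma_s)-a_j(Y_{s'}\gamma_{s'})|\le6\sigma,\qquad1\le j\le7.$$
As $\int w\ge\frac12$, this forces $s=s'$. So the finite set has at most $C\sigma^{-4}$ elements. The slice is therefore covered by $C\sigma^{-4}$ cubes of side $24\sigma$.
\end{proof}

\begin{Lem}\label{wandering}
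For $T,n_+,n_-\ge1$ and small $\delta$,
$$|E_1(T)|\le C(Th^2)^{-3},\qquad|E_3(n_+,n_-,\delta)|\le C\delta^2h^{-6}.$$
\end{Lem}
\begin{proof}
We repeatedly use the following fact. A connected set which misses the boundary of a compact set is either contained in that set or disjoint from it.

Let $\mathcal N^\pm$ be the family of arcs $\gamma\subset Q$ with $G^{\pm n}(\gamma)\subset K^+\setminus B$ for $1\le n\le T$. Let $N$ be a finite union of members of $\mathcal N^+$. Then $\widehat N\subset Q$. For $1\le n\le T$, the boundary of $G^n(\widehat N)$ lies in $K^+\setminus B$. The area of $G^n(\widehat N)$ is less than that of $B$, so $G^n(\widehat N)\cap B=\emptyset$. Also $G^n(\widehat N)\subset K^+$, since the components of $S\setminus K^+$, if any, are unbounded. Thus $G(\widehat N),\dots,G^T(\widehat N)$ are pairwise disjoint subsets of $K^+$ of equal area.

It follows that $\mathcal N^+$ is $\sigma$-thin in the coordinates of the box, with $\sigma=\area(K^+)/(Th^2)$. The same holds for $\mathcal N^-$. If $s\in E_1(T)$, then by \eqref{independent} its arc satisfies $X\in\mathcal N^-$ and $\varphi_s(X)\in\mathcal N^+$. Lemma \ref{matching} and Fubini's theorem give the first estimate.

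For the second, choose at most $C\delta^{-2}$ discs of radius $2\delta$ such that every subset of $K^+$ of diameter less than $\delta$ lies in one of them. Fix two of these discs, $\Delta^+$ and $\Delta^-$. Now let $\mathcal N^\pm$ be the family of arcs $\gamma\subset Q$ with $G^{\pm n_\pm}(\gamma)\subset\Delta^\pm$. If $N$ is a finite union of members of $\mathcal N^\pm$, the boundary of $G^{\pm n_\pm}(\widehat N)$ lies in $\Delta^\pm$. The set $S\setminus\Delta^\pm$ is connected and has larger area than $B$. Hence $G^{\pm n_\pm}(\widehat N)\subset\Delta^\pm$, and both families are $C\delta^2h^{-2}$-thin.

By \eqref{independent}, each $s\in E_3(n_+,n_-,\delta)$ belongs to the set of Lemma \ref{matching} for one of the $C\delta^{-4}$ pairs of discs. So $|E_3|\le C\delta^{-4}(\delta^2h^{-2})^3$.
\end{proof}

\begin{Lem}\label{fixed}
For all $q\ge1$ and $\eta>0$, we have $|E_2(q,\eta)|\le C\eta^{1/8}$.
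\end{Lem}
\begin{proof}
Put $\epsilon=\eta^{1/8}$. We may assume $\epsilon\le\frac14$. For $s\in E_2(q,\eta)$ choose an arc $X_s$ as in the definition, and put
$$X_s^+=\varphi_s(X_s),\qquad X_s^-=G^q(X_s^+).$$
By \eqref{independent}, $|G^q\varphi_s(z)-z|<\eta$ on $X_s$. In particular, $X_s^-$ is within Hausdorff distance $\eta$ of $X_s$.

Suppose $\varphi_s(z)=\varphi_{s'}(z')$ with $z\in X_s$ and $z'\in X_{s'}$. Applying $G^q$ gives $|z-z'|<2\eta$. Comparing the first coordinates of $\varphi_s(z)$ and $\varphi_{s'}(z')$ then gives $|s_0-s_0'|<2\eta$. Since $G^q$ is injective, we conclude that
\begin{equation}\label{disjoint}
|s_0-s_0'|\ge2\eta\quad\Longrightarrow\quad X_s^+\cap X_{s'}^+=\emptyset\ \text{ and }\ X_s^-\cap X_{s'}^-=\emptyset.
\end{equation}

Divide the range of $s_0$ into at most $C\epsilon^{-1}$ intervals of length at most $\epsilon$. Consider one of them, with midpoint $t$. If $s_0$ lies in it, then by \eqref{shear} and the Lipschitz property of $p_j$,
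\begin{equation}\label{recover}
\big|p_j(X_s^+)-p_j\big(X_s^-+(t,0)\big)-s_j\big|\le C\epsilon,\qquad1\le j\le7.
\end{equation}
Classify these parameters further by the values, to within $\epsilon$, of the six bounded numbers $m_i(X_s^+)$ and $m_i(X_s^-+(t,0))$. In all, $E_2(q,\eta)$ is divided into at most $C\epsilon^{-7}$ classes.

Fix a member $s'$ of a class, and let $s$ be any other member. Either $|s_0-s_0'|<2\eta$, or \eqref{disjoint} applies. In the second case Lemma \ref{height lemma} and \eqref{recover} give $|s-s'|\le C\epsilon$. So each class has outer measure at most $C(\eta+\epsilon^8)\le C\epsilon^8$, and the total is at most $C\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 1}]
\textbf{Step 1.} For each $k$ put $G_k=\Psi_k\circ f\circ\Phi_{k-1}$. This area-preserving homeomorphism does not depend on $s^{(k)}$, and
\begin{equation}\label{conjugate}
\Psi_k\circ g\circ\Psi_k^{-1}=G_k\circ\phi_k.
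\end{equation}
Write $h=h_k$. With a constant $C_2$ to be chosen in Step 2, set
$$T=\lfloor(C_1h)^{-A}\rfloor,\qquad T'=(C_1/h)^A,\qquad\eta=C_2h^{40A-1},\qquad\delta=C_2h^{40A}.$$
Call $k$ \emph{bad} if $s^{(k)}$ belongs to
$$E_1(T)\ \cup\bigcup_{q\le T'}E_2(q,\eta)\ \cup\bigcup_{n_+,n_-\le T'}E_3(n_+,n_-,\delta),$$
where the sets are formed with the box $b_k$ and the map $G_k$. This is an open condition on the parameters, so it is measurable. Fix all parameters other than $s^{(k)}$ and apply Lemmas \ref{wandering} and \ref{fixed}. For large $k$, the probability that $k$ is bad is at most
$$Ch^{-8(r+3)}\big(h^{3A-6}+h^{4A-1/8}+h^{78A-6}\big)\le Ch^{r+6}.$$
There are at most $Ch^{-2}$ boxes of each size $h=2^{-n}$. By the Borel--Cantelli lemma, almost surely only finitely many $k$ are bad.

\textbf{Step 2.} Let $X$ be a continuum of small diameter $\rho$ with orbit in $K$. Let $b_k$ be the box given by Lemma \ref{box lemma}, and let $X'=\Psi_k(X)$. Then $X'$ is transversal and $T\le\rho^{-A}\le T'$. By \eqref{conjugate}, the iterates of $X'$ under $G_k\circ\phi_k$ lie in $\Int K^+$, and they miss $B_k$ at all times $n\neq0$ with $-T^-(X)<n<T^+(X)$.

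So if $X$ violates (1), then $s^{(k)}\in E_1(T)$. The maps $\Psi_k$ are uniformly Lipschitz by (P1), and the charts are bi-Lipschitz. Therefore, for a suitable constant $C_2$, a violation of (2) gives $s^{(k)}\in E_2(q,\eta)$, and a violation of (3) gives $s^{(k)}\in E_3(n_+,n_-,\delta)$. In every case $k$ is bad. Since $h_k\le C_1\rho$, Step 1 shows that this is impossible when $\rho$ is small enough.
\end{proof}

\subsection{Invariant circles}
We now derive the dynamical consequences. They hold for all circles and all rotation numbers at once.

\begin{The}\label{main 2}
Let $f$ be any area-preserving homeomorphism of $S$, and let $\Phi$ be the random $C^r$ diffeomorphism \eqref{product}. Almost surely, $g=f\circ\Phi$ has the following properties.
\begin{enumerate}[(1)]
\item The set of exceptional points with orbit in $K$ is zero-dimensional.
\item On every periodic circle with orbit in $K$, the return map is conjugate to an irrational rotation.
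\item If such a circle is bi-H\"older, then its rotation number is Diophantine, and the conjugacy and its inverse are H\"older continuous.
\end{enumerate}
\end{The}

\begin{proof}
Assume that $g$ satisfies the conclusion of Theorem \ref{main 1}.

(1). It suffices to show that the sets \eqref{exceptional} contain no continuum. If $W_k(g)$ contains one, it contains one, $X$, of diameter $\rho\le\rho_0$ with $(\Lambda+1)\rho<1/k$. Then $T^\pm(X)=\infty$, contrary to Theorem \ref{main 1} (1).

Suppose that $\Pi_k(g)$ contains a continuum. Choose a point $z$ of it whose least period $q$ is maximal. All nearby points of the continuum also have least period $q$. A small subcontinuum $X$ through $z$ then has $T^+(X)=q$ and $g^q|_X=\mathrm{id}$. This contradicts Theorem \ref{main 1} (2).

(2). Otherwise the circle contains an arc of points which are periodic or non-recurrent for a power of $g$. These points are exceptional for $g$, contrary to (1).

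(3). Let $\Gamma$ have least period $k$ and a parametrization $u$ satisfying \eqref{biholder}. The circles $\Gamma,g\Gamma,\dots,g^{k-1}\Gamma$ are distinct minimal sets of $g^k$, so they are disjoint. Let $F=u^{-1}\circ g^k\circ u$. Let $\omega$ be its rotation number and $\mu$ its invariant probability measure. The map $t\mapsto\mu([0,t])$ conjugates $F$ to the rotation by $\omega$. So for an open interval $J\subset\s$,
\begin{equation}\label{return}
F^j(J)\cap J\neq\emptyset\quad\Longrightarrow\quad\|j\omega\|<\mu(J).
\end{equation}
In the rest of the proof, constants may depend on $g$ and $\Gamma$.

\textbf{Step 1.} Put $M=40AL(L+1)+1$. We claim that every open interval $J$ of sufficiently small length $\ell$ has the following properties.
\begin{enumerate}[(a)]
\item $F^j(J)\cap J\neq\emptyset$ for some $1\le j\le\ell^{-M}$.
\item If $1\le q\le1/\ell$ and $F^j(J)\cap J=\emptyset$ for $0<j<q$, then $\|F^q(t)-t\|\ge\ell^M$ for some $t\in J$.
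\item If $1\le n_\pm\le n\le1/\ell$ and $F^j(J)\cap J=\emptyset$ for $0<j\le n$, then $F^{n_+}(J)$ or $F^{-n_-}(J)$ has length at least $\ell^M$.
\end{enumerate}
Let $t_0$ be the midpoint of $J$. By \eqref{biholder}, the distance from $u(t_0)$ to $\Gamma\setminus u(J)$ is at least $L^{-1}(\ell/2)^L$. The other circles $g^i\Gamma$ are at a fixed positive distance from $\Gamma$. So for small $\ell$ there is an arc $X\subset u(J)$ through $u(t_0)$, of diameter $\rho=\ell^{L+1}$, with
\begin{equation}\label{one strand}
U(X)\cap\bigcup_ig^i\Gamma\subset u(J).
\end{equation}
Thus $g^m(X)$ can meet $U(X)$ only if $m=kj$ and $F^{|j|}(J)\cap J\ne\emptyset$. Also $k/\ell\le\rho^{-A}$ for small $\ell$. Finally, if $d(u(t),u(t'))\ge\rho^{40A}$, then $\|t-t'\|\ge(\rho^{40A}/L)^L\ge\ell^M$. Now (a), (b) and (c) follow from the three parts of Theorem \ref{main 1}.

\textbf{Step 2.} We show that $\omega$ is Diophantine. Let $q=q_n$ be large, and divide $\s$ into $2q$ intervals of length $\ell=1/(2q)$. The interior $J$ of one of them has $\mu(J)\le1/(2q)$. By \eqref{convergents} and \eqref{return}, $F^j(J)\cap J=\emptyset$ for $0<j<q$. By (b), there is $t$ with $\|F^q(t)-t\|\ge\ell^M$.

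One of the two open intervals with endpoints $t$ and $F^q(t)$ has $\mu$-measure $\|q\omega\|$. It contains an open interval $I$ of length $\ell^M$. By \eqref{convergents} and \eqref{return} again, $F^j(I)\cap I=\emptyset$ for $0<j<q_{n+1}$. Applying (a) to $I$ gives
$$q_{n+1}\le\ell^{-M^2}=(2q_n)^{M^2}.$$
Hence there are $0<c\le1$ and $\tau\ge1$ with $\|j\omega\|\ge cj^{-\tau}$ for all $j\ge1$.

\textbf{Step 3.} We compare $\mu$ with length. By (a) and \eqref{return}, every short interval $J$ satisfies
\begin{equation}\label{lower}
\mu(J)\ge c|J|^{M\tau}.
\end{equation}

For the opposite bound, let $I$ be an interval with $\mu(I)=\beta$ small. Let $n$ be the least denominator $q_i$ with $q_i\ge8/\beta$. By \eqref{convergents}, $n\le C\beta^{-\tau}$, and every point of $\s$ is within $2/n\le\beta/4$ of one of the points $\omega,2\omega,\dots,n\omega$.

Put $p=\lceil n^\tau/c\rceil$, so that $n\le p\le C\beta^{-\tau^2}$. Choose an open interval $J$ of length $1/p$ with $\mu(J)\le1/p$. By \eqref{return}, $F^j(J)\cap J=\emptyset$ for $0<j\le n$. Since $\mu(J)\le\beta/8$, there are $1\le n_\pm\le n$ with $F^{n_+}(J)\subset I$ and $F^{-n_-}(J)\subset I$. By (c),
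\begin{equation}\label{upper}
|I|\ge p^{-M}\ge C^{-1}\mu(I)^{M\tau^2}.
\end{equation}
By \eqref{lower} and \eqref{upper}, the map $t\mapsto\mu([0,t])$ and its inverse are H\"older continuous. Composing with $u^{-1}$ proves (3).
\end{proof}

\section{Application}
The map $\Phi$ is only finitely differentiable. We obtain results in every class $C^r$, including $C^\infty$, by truncating the product \eqref{product}.

\begin{Lem}\label{truncation}
Fix $K$. Let $\F$ be a closed subset of the space of area-preserving homeomorphisms of $S$, with the compact-open topology. Suppose that no element of $\F$ has all three properties in Theorem \ref{main 2}. Then $\D^r\setminus\F$ is open and dense in $\D^r$, for every $1\le r\le\infty$.
\end{Lem}
\begin{proof}
Openness is clear. Let $\mathcal U$ be a neighbourhood of $f\in\D^r$. There is a finite $r'\le r$ such that $f\circ\psi\in\mathcal U$ for every smooth area-preserving $\psi$ which is supported in a given compact set and is close enough to the identity in $C^{r'}$. Carry out the construction of Section 3 with $r'$ in place of $r$, and with $n_0$ large. By (P1) and (P2), $f\circ\Phi_k\in\mathcal U$ for all $k$. By Theorem \ref{main 2}, we can choose the parameters so that $f\circ\Phi\notin\F$. Since $\F$ is closed, $f\circ\Phi_k\notin\F$ for large $k$.
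\end{proof}

\begin{The}\label{generic Denjoy}
For $1\le r\le\infty$ there is a residual set $\mathcal R\subset\D^r$ such that every $f\in\mathcal R$ has the following properties.
\begin{enumerate}[(1)]
\item The set of exceptional points of $f$ is zero-dimensional.
\item On every periodic Jordan curve of $f$, the return map is conjugate to an irrational rotation.
\item For every compact invariant set $Z$, the set of points $z\notin Z$ with $d(f^nz,Z)\to0$ as $|n|\to\infty$ is totally disconnected.
\end{enumerate}
\end{The}
\begin{proof}
For each $K$ and integers $k,l\ge1$, let $\F(K,k,l)$ be the set of area-preserving homeomorphisms $f$ for which $W_k(f)$ or $\Pi_k(f)$ contains a continuum of diameter at least $1/l$. The continua in $K$ of diameter at least $1/l$ form a compact space for the Hausdorff distance. The conditions in \eqref{exceptional} are closed in $(f,z)$. Hence $\F(K,k,l)$ is closed. Its elements violate Theorem \ref{main 2} (1), so Lemma \ref{truncation} applies.

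Let $\mathcal R$ be the intersection of the countably many sets $\D^r\setminus\F(K,k,l)$. For $f\in\mathcal R$, the exceptional points form a countable union of totally disconnected compact sets. This proves (1). Part (2) follows as in Theorem \ref{main 2}. The points in (3) have relatively compact orbits and are not recurrent, so (3) also follows from (1).
\end{proof}

Part (3) is a topological Kupka--Smale property which holds for all compact invariant sets simultaneously. It is a counterpart, for arbitrary orbits, of the generic total disconnectedness of minimal homoclinic orbits in \cite{CY}.

\begin{The}\label{generic Mather}
Let $\omega$ be a Liouville number and $1\le r\le\infty$. There is a residual set $\mathcal R_\omega\subset\D^r$ such that no $f\in\mathcal R_\omega$ has a periodic bi-H\"older circle with rotation number $\omega$.
\end{The}
\begin{proof}
For each $K$ and integers $k,L\ge1$, let $\F_\omega(K,k,L)$ be the set of area-preserving homeomorphisms $f$ for which
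$$f^k\circ u=u\circ F$$
for some $u$ and $F$ as follows. The map $u:\s\to S$ satisfies \eqref{biholder}, and the orbit of its image lies in $K$. The map $F$ is an orientation-preserving circle homeomorphism with rotation number $\omega$.

This set is closed. Indeed, let $f_i\to f$, with corresponding maps $u_i$ and $F_i$. By the Arzel\`a--Ascoli theorem we may assume that $u_i\to u$ uniformly. The limit satisfies \eqref{biholder}. Its image is $f^k$-invariant and has orbit in $K$. Put $F=u^{-1}\circ f^k\circ u$. Both $u_i\circ F_i$ and $u_i\circ F$ converge uniformly to $u\circ F$. By the lower bound in \eqref{biholder}, $F_i\to F$ uniformly. So $F$ preserves orientation and has rotation number $\omega$.

A nonzero integer multiple of a Diophantine number is Diophantine. Hence no element of $\F_\omega(K,k,L)$ has the properties in Theorem \ref{main 2}. By Lemma \ref{truncation}, each set $\D^r\setminus\F_\omega(K,k,L)$ is open and dense. Let $\mathcal R_\omega$ be their intersection.
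\end{proof}

\begin{Rem}
\begin{enumerate}[(1)]
\item The perturbations $\Phi_k$ are Hamiltonian and compactly supported. So the same proofs work within a Hamiltonian isotopy class, and within the class of exact monotone twist maps of the cylinder. In the latter class, homotopically non-trivial invariant circles are Lipschitz graphs by Birkhoff's theorem. We thus recover the destruction theorem of \cite{Ma88} without using minimal configurations.
\item The regularity of the circle enters Theorem \ref{main 2} through \eqref{one strand} and the comparison of lengths with diameters. It ensures that a close return in $S$ is a close return along the circle. Theorem \ref{generic Denjoy} needs no such condition. Whether Theorem \ref{generic Mather} holds for arbitrary Jordan curves is left open.
\end{enumerate}
\end{Rem}

Finally, the arithmetic condition of KAM theory is necessary as well as sufficient for the robust existence of a bi-H\"older invariant circle, with or without twist.

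\begin{Cor}
For $\omega\in\R$, let $\mathcal I_\omega\subset\D^\infty$ be the set of maps which have an invariant bi-H\"older circle with rotation number $\omega$. If $\omega$ is Diophantine, then $\mathcal I_\omega$ has non-empty interior. Otherwise $\mathcal I_\omega$ is meagre.
\end{Cor}
\begin{proof}
The second assertion follows from Theorem \ref{generic Mather}. For the first we use Moser's theorem in its $C^\infty$ form \cite{Mo,Bo}: if $\omega$ is Diophantine, every exact area-preserving map which is $C^\infty$-close to $(\vartheta,I)\mapsto(\vartheta+\omega+I-I_0,I)$ on an annulus around $I=I_0$ has a smooth invariant circle with rotation number $\omega$.

Take symplectic polar coordinates $(\vartheta,I)$ on a small disc in $S$. Choose $f_0\in\D^\infty$, supported in this disc, which has the above form near a circle $I=I_0$. Every $f\in\D^\infty$ near $f_0$ is exact on this annulus, because the circles $I=\mathrm{const}$ bound discs whose areas $f$ preserves. So $f_0$ is an interior point of $\mathcal I_\omega$.
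\end{proof}

\end{document}
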